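\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Aff}{\operatorname{Aff}}

\begin{document}

\title[$K(\pi,1)$ problem for strictly Morse functions]{The $K(\pi,1)$ problem for spaces of strictly Morse polynomials and morsifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli orbifold of strictly Morse complex polynomials of degree $d\geq 3$ in $n$ variables is a $K(\pi,1)$ space if and only if $n(d-2)\le d$, i.e. only in the cases covered by the theorems of Lyashko, Looijenga and Jaworski. We also prove a local converse of the Lyashko--Looijenga theorem: for a generic singularity of any non-simple $\mu=\mbox{const}$ stratum, the complement of the bifurcation diagram of functions is not a $K(\pi,1)$ space.
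\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A family of holomorphic functions carries two standard hypersurfaces: the {\em discriminant}, formed by the functions with critical value zero, and the {\em bifurcation diagram of functions}, formed by those with fewer critical values than a generic member. The question whether the complements of such hypersurfaces are $K(\pi,1)$ spaces goes back to R.~Thom and V.I.~Arnold, see \cite{AP}. This paper deals with the second hypersurface.

E.~Looijenga \cite{Lo} and O.V.~Lyashko \cite{Ly} proved that for a simple singularity its complement covers a configuration space of the plane, and so is aspherical. P.~Jaworski \cite{Jaw} obtained the same result for the polynomial deformations of parabolic singularities, with the modulus running over all its values; see also \cite{HR}. There are similar theorems for other simple objects, see e.g. \cite{Gor}. For more complicated singularities the covering property is lost \cite{Vprob}. The braids traced by their critical values have been studied (see \cite{Lon}), but the $K(\pi,1)$ problem seems to have remained open. The nearest negative results concern discriminants of complete intersections: the example of H.~Kn\"orrer \cite{Kn}, and the four curve singularities recently found in \cite{CHQY}.

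Below we solve this problem for polynomials of all degrees in any number of variables, and for generic singularities of all $\mu=\mbox{const}$ strata.

\subsection{Stating the problem}
Let $d\geq 3$. Denote by $\PP=\PP_{n,d}$ the space of polynomials $\C^n\to\C$ of degree $d$ whose leading form has an isolated critical point. Counted with multiplicities, such a polynomial has $(d-1)^n$ critical points.

\begin{definition} \rm
A function is {\em strictly Morse} if its critical points are non-degenerate and have pairwise different critical values. For a family of functions with parameter space $W$, we write $W^\circ$ for the set of its strictly Morse members. The set $\Sigma=W\setminus W^\circ$ is the {\em bifurcation diagram of functions}.
\end{definition}

The group $\Aff_n$ of affine transformations of $\C^n$ acts on $\PP^\circ$ with finite stabilizers. The homotopy groups of the orbifold $\PP^\circ/\Aff_n$ are, by definition, those of the homotopy quotient.

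\begin{theorem}
\label{glob}
The orbifold $\PP^\circ_{n,d}/\Aff_n$ is a $K(\pi,1)$ space if and only if $n(d-2)\le d$, that is, $n=1$ or $(n,d)$ is one of the pairs $(2,3)$, $(2,4)$, $(3,3)$.
\end{theorem}

The ``if'' part restates the covering theorems mentioned above; the new part is ``only if''.

\subsection{The local problem}
Let $f$ be an isolated function singularity with Milnor number $\mu$, and let $B\subset\C^\mu$ be a small ball in the base of its miniversal deformation $\{F_\lambda\}$. Only the critical points of $F_\lambda$ close to the origin are taken into account. Put $X(f)=B^\circ$; the homotopy type of this space depends only on the stable equivalence class of $f$. The {\em $\mu=\mbox{const}$ stratum} $S\subset B$ consists of all $\lambda$ such that $F_\lambda$ has a single critical point. For $\lambda\in S$ we write $X(F_\lambda)$ for the space associated with this point.

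\begin{theorem}
\label{loc}
If $f$ is not simple, then $X(F_\lambda)$ is not a $K(\pi,1)$ space for all $\lambda$ in an open dense subset of $S$.
\end{theorem}

Together with the Lyashko--Looijenga theorem, this gives a characterization of the classes $A_\mu$, $D_\mu$, $E_6$, $E_7$, $E_8$.

\begin{corollary}
A singularity is simple if and only if the complement of the bifurcation diagram of functions is a $K(\pi,1)$ space for all singularities of its $\mu=\mbox{const}$ stratum. \hfill $\Box$
\end{corollary}

Theorem \ref{loc} includes the parabolic singularities. This does not contradict \cite{Jaw}, because in $X(f)$ the modulus stays in a small disc. We do not know whether the words ``open dense subset'' can be omitted, and we make no claims about complements of discriminants.

\subsection{About the methods}
The Lyashko--Looijenga map, which sends a function to the set of its critical values, turns loops of strictly Morse functions into braids. We use it to detect systems of commuting loops. In an aspherical space such a system spans a torus, and we show that the homology of our spaces is too small to contain the tori obtained in this way.

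The first commuting systems come from splittings of a singularity into exactly two critical points. A parabolic singularity splits in this way only for special values of its modulus, see \cite{Jaw2}, and \cite{V4} for the real forms of $X_9$. By Zariski's specialization argument (cf. \cite{Di}, Chapter 4), the commutation relations persist for the other values, although the splitting does not. This gives one commuting loop more than the dimension allows. A similar effect makes generic sections of aspherical varieties non-aspherical in \cite{Hat} and \cite{DPS}.

Non-asphericity does not pass formally from a singularity to a family containing it, as Jaworski's theorem shows. The main step is therefore to keep the extra loop in an arbitrarily large family. For this we construct tori of the largest possible dimension in the strata of the exceptional singularities $Q_{10}$, $Z_{11}$ and $E_{12}$. The hyperbolic singularities are not adjacent to these strata and are treated separately in \S\ref{hyp}.

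\section{An invariant of spaces of strictly Morse functions}

\subsection{Standard facts}
\label{facts}
We use Arnold's classification and normal forms (\cite{AVGZ}, vol.~I, \S\S 12, 15, 16), and the following properties of the base $B$ of a miniversal deformation. A survey of them is given in \S\S 2, 3.1 of \cite{HR}.

\begin{itemize}
\item[(a)] The germ of $B$ at any point $\lambda$ is the product of the miniversal bases of all critical points of $F_\lambda$, compatibly with critical values.

\item[(b)] If all critical values of $F_\lambda$ coincide, then $\lambda\in S$. This follows from the connectedness of Dynkin diagrams \cite{Gab}.

\item[(c)] The self-equivalences of a miniversal deformation induce a finite group of automorphisms of the germ of its base (\cite{He}, Theorems 4.14 and 5.4).
\end{itemize}

For a function $F$ with finitely many critical points, $\operatorname{Res}_F\varphi$ denotes the sum over these points of the Grothendieck residues of the form $\varphi\,dx/(\partial_1F\cdots\partial_nF)$. It depends only on the class of $\varphi$ in the Jacobian algebra of $F$. The residue at one point is non-zero on the socle of its local algebra; at a Morse point it equals $\varphi/\operatorname{Hess}F$.

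\subsection{Commuting systems}
Let $Y$ be a space with a map to the space of $\mu$-element subsets of $\C$; for $Y=W^\circ$ this is the Lyashko--Looijenga map. Denote by $\hat Y$ the finite covering of $Y$ on which the elements $u_1,\dots,u_\mu$ of these subsets are numbered. A loop in $Y$ is {\em pure} if it lifts to a loop in $\hat Y$. Its {\em winding vector} consists of the winding numbers of all functions $u_i-u_j$ along this lift.

\begin{definition} \rm
A {\em commuting system of rank $r$} in $Y$ is a set of $r$ pure loops with a common base point, which commute in $\pi_1(Y)$ and have linearly independent winding vectors. The greatest rank of such a system is denoted by $\rho(Y)$.
\end{definition}

\begin{lemma}
\label{obs}
If $Y$ is a $K(\pi,1)$ space and $\rho(Y)\geq r$, then some product of $r$ classes $d\log(u_i-u_j)$ is non-zero in $H^r(\hat Y,\C)$.
\end{lemma}

\noindent
{\it Proof.} Since $\hat Y$ is aspherical, the commuting system extends to a map of the torus $\T^r$ to $\hat Y$. The integrals of our products over this torus are, up to the factor $(2\pi i)^r$, the maximal minors of the matrix of winding vectors. \hfill $\Box$

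\subsection{Two constructions of tori}
A collection of nowhere vanishing functions on $\T^k$ has {\em full winding rank} if their classes span $H^1(\T^k,\Q)$. For $k=0$ the torus is a point and this condition is empty.

\begin{lemma}
\label{algtor}
Let $h_1,\dots,h_k$ be algebraically independent nowhere vanishing regular functions on an irreducible algebraic variety $Z$. Then they have full winding rank on some torus $\T^k\to Z$.
\end{lemma}

\noindent
{\it Proof.} Passing to a locally closed subvariety, we can assume that $(h_1,\dots,h_k)$ is a finite unramified covering of the complement of a hypersurface $\{P=0\}\subset\C^k$. Choose a torus $\{|h_i|=r_i\}$ on which one monomial of $P$ exceeds the sum of the others in absolute value, and take a component of its preimage. \hfill $\Box$

\begin{lemma}
\label{loctor}
Let $(Z,0)$ be an irreducible $k$-dimensional analytic germ, and $A\subsetneq Z$ an analytic subset. Suppose that holomorphic functions $h_1,\dots,h_m$ have no zeros outside $A$, and the set of their common zeros is $\{0\}$. Then they have full winding rank on some torus $\T^k\to Z\setminus A$, which can be chosen arbitrarily close to $0$.
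\end{lemma}

\noindent
{\it Proof.} We use induction on $k$, the case $k=0$ being trivial. We can assume that $Z$ is normal. Let $Z_1$ be an irreducible component of $\{h_1=0\}$; it is also a component of $A$. Let $A_1\subsetneq Z_1$ consist of the points that are singular on $Z$ or $Z_1$, or lie on other components of $A$. The functions $h_i$ that do not vanish identically on $Z_1$ satisfy the hypothesis of the lemma on $(Z_1,A_1)$. So they have full winding rank on a torus $\theta:\T^{k-1}\to Z_1\setminus A_1$.

Let $p$ be the projection of a smooth tubular neighborhood of $Z_1\setminus A_1$ in $Z$. Near any point of $Z_1\setminus A_1$, the function $h_1$ is a power of a local equation of $Z_1$. Hence for small $\varepsilon$ the set of pairs $(\tau,z)$ with $p(z)=\theta(\tau)$ and $|h_1(z)|=\varepsilon$ is a finite covering of $\T^{k-1}\times S^1$, by the map $(\tau,z)\mapsto(\tau,h_1(z))$. Any component of this set is the desired torus. \hfill $\Box$

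\section{Realization of commuting systems near unimodal singularities}

\subsection{Six quasihomogeneous singularities}
\label{six}
Let $g$ be one of the polynomials in Table \ref{tab}, and $\nu$ its Milnor number (the subscript in the notation of its class). Choose the weights of the variables so that $g$ has weight 1. A monomial basis of the local algebra of $g$ contains exactly one monomial $e$ of weight $\geq1$. It spans the socle, and its weight is $1$ for the three parabolic classes and greater than $1$ for the three exceptional ones.

\begin{table}
\caption{Parabolic and exceptional models}
\label{tab}
\begin{tabular}{|c|l|l|l|l|}
\hline
Class & $g$ & $e$ & Perturbation & Critical points \\
\hline
$P_8$ & $x^3+y^3+z^3$ & $xyz$ & $g+\varepsilon x$ & $D_4,\ D_4$ \\
$X_9$ & $x^3y+y^4$ & $xy^3$ & $g+\varepsilon y^3$ & $E_7,\ A_2$ \\
$J_{10}$ & $x^3+y^6$ & $xy^4$ & $g+\varepsilon x$ & $A_5,\ A_5$ \\
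\hline
$Q_{10}$ & $x^2z+y^3+z^4$ & $yz^3$ & $g+\varepsilon y$ & $D_5,\ D_5$ \\
$Z_{11}$ & $x^3y+y^5$ & $xy^4$ & $g+\varepsilon y^4$ & $X_9,\ A_2$ \\
$E_{12}$ & $x^3+y^7$ & $xy^5$ & $g+\varepsilon x$ & $A_6,\ A_6$ \\
\hline
\end{tabular}
\end{table}

Let $V\cong\C^{\nu-2}$ be the span of the basis monomials other than $1$ and $e$. Put $g_t=g+te$, and let $M$ be the space of polynomials
\begin{equation}
\label{vers}
c+g_t+v,\qquad c,t\in\C,\quad v\in V.
\end{equation}
It is a miniversal deformation of $g$, whose $\mu=\mbox{const}$ stratum is $\{v=0\}$. The parameter $t$ is a modulus: each equivalence class contains only finitely many germs $g_t$.

Let $N$ be a common denominator of the weights. An element $s\in\C^*$ acts on $M$ by multiplying the coefficient of any monomial of weight $\omega$ by $s^{N(1-\omega)}$. This is a dilation of the variables followed by the multiplication of the function by $s^N$, so all critical values are multiplied by $s^N$.

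\begin{lemma}
\label{split}
If $g$ is a simple singularity or a polynomial from Table \ref{tab}, and $\nu$ is its Milnor number, then $\rho(X(g))\geq\nu-1$.
\end{lemma}

\noindent
{\it Proof.} We use induction on $\nu$. If $\nu>1$, then $g$ has arbitrarily small perturbations with exactly two critical points $g'$, $g''$, to which the lemma already applies. Indeed, a simple singularity is adjacent to one with Milnor number $\nu-1$, and the other perturbations are shown in the table. (The point of class $X_9$ in its fifth row is equivalent to the polynomial in the second row.)

The two critical values are different by \S\ref{facts}(b). By \S\ref{facts}(a), the space $X(g)$ then contains $X(g')\times X(g'')$. This gives a commuting system of rank $\nu-2$. Along its loops, the difference of any two critical values arising from $g'$ and from $g''$ has winding number zero. Add the orbit of the base point under the circle $\{|s|=1\}$, which acts in the same way for simple singularities. This loop is central in $\pi_1(X(g))$, and all its winding numbers are equal to $N$. \hfill $\Box$

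\subsection{Changing the modulus}
\label{change}
In the parabolic case let $V_t^\circ$ be the set of all $v\in V$ for which $g_t+v$ is strictly Morse. Choose a set $\Theta\subset\C$ with finite complement such that (\ref{vers}) is a miniversal deformation of $g_t$ for all $t\in\Theta$, and the spaces $V_t^\circ$ form a locally trivial bundle $(\Theta\times V)^\circ\to\Theta$. This is possible because any morphism of algebraic varieties is a fibration over a Zariski open set. The dilations fix $t$ and contract $V$, hence
\begin{equation}
\label{fib}
X(g_t)\simeq V_t^\circ\qquad\mbox{for } t\in\Theta.
\end{equation}

\begin{definition} \rm
A germ $g_t$ is {\em admissible} if either $g$ is parabolic and $t\in\Theta$, or $g$ is exceptional and $t\neq0$.
\end{definition}

\begin{proposition}
\label{gain}
Let $g_t$ be admissible, and let $U$ be any small neighborhood of the origin in $V$, regarded as the family of functions $g_t+v$. Then $\rho(U^\circ)\geq\nu-1=\dim U+1$.
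\end{proposition}

Constant terms play no role here, so we regard $\Sigma$ as a hypersurface germ in $\C\times V$. Let $P(t,v)=0$ be its reduced equation.

\begin{lemma}
\label{red}
The germ $P(0,v)$ is non-zero and has no multiple factors.
\end{lemma}

\noindent
{\it Proof.} Suppose that a function $G=g+v$ has a {\em simple} critical value $u$, i.e. one attained at a single critical point $p$, which is Morse. By \S\ref{facts}(a), there is a vector field $\xi$ near $G$ in $M$ that moves $u$ with unit speed and fixes the other critical values. Its flow preserves $\Sigma$. Regarded as a polynomial, the vector $\xi(G)$ equals $1$ at $p$ and is zero in the local algebras of all other critical points. Therefore $\operatorname{Res}_G\xi(G)=1/\operatorname{Hess}G(p)\neq0$.

On the other hand, let $\varphi$ be a monomial of weight less than 1. Then $\operatorname{Res}_{g+v}\varphi$ is a holomorphic quasihomogeneous function of $v$, whose weight is that of $\varphi$ minus that of $e$. This number is negative, so the function is zero. Thus $\xi$ is transversal to the hyperplane $\{t=0\}$. Near $G$, the set $\Sigma$ is then a cylinder over its intersection with this hyperplane, and $P(0,v)$ is non-zero and reduced there.

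It remains to check that the functions without simple critical values form a set of codimension at least 2 in the $(\nu-1)$-dimensional space of polynomials $c+g+v$. On this space the Lyashko--Looijenga map is quasihomogeneous with positive weights, and its zero fiber is one point by \S\ref{facts}(b). So this map is finite. A function without simple critical values has at most $\nu/2$ different ones. Hence our set has dimension at most $\nu/2$, which is less than $\nu-2$. \hfill $\Box$
\medskip

\noindent
{\it Proof of Proposition \ref{gain}.} Choose linear coordinates $v=(z,w)$, $z\in\C$, in which $P$ is a Weierstrass polynomial in $z$ up to a unit. Choose two small balls and a Weierstrass polydisc
$$B_1\subset\Pi_z\times\Pi_w\subset B_2\subset V.$$
By Lemma \ref{red}, there is a point $v_0=(z_0,w_0)\in B_1$ such that $P(0,v_0)\neq0$ and all roots of $P(0,z,w_0)$ are simple. Surround these roots by small disjoint discs not containing $z_0$. Let $\Delta\subset\C$ be a disc around $0$, so small that the roots of $P(t,z,w_0)$ stay in these discs for all $t\in\Delta$.

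Put $\Omega_i=(\Delta\times B_i)\setminus\Sigma$ and $\Omega_i^*=\Omega_i\setminus\{t=0\}$. By the Milnor--L\^e fibration theorem \cite{Le}, both $\Omega_i^*$ are fiber bundles over $\Delta\setminus0$ if $\Delta$ is small enough. Take any $t_0\in\Delta\setminus 0$, and let $\pi^{(i)}$ be the fundamental group of the fiber of $\Omega_i^*$ over $t_0$. Then
$$\pi_1(\Omega_i^*)=\pi^{(i)}\rtimes\langle m\rangle,$$
where $m$ is the circle $\{|t|=|t_0|,\ v=v_0\}$. The divisor $\{t=0\}$ in $\Omega_1$ is smooth and connected, so $\pi_1(\Omega_1)$ is the quotient of $\pi_1(\Omega_1^*)$ by the relation $m=1$.

Let $H\subset\pi^{(2)}$ be generated by the loops that lie in $\Pi_z\times\{w_0\}$ and avoid the small discs. These loops avoid $\Sigma$ for all $t\in\Delta$ simultaneously, hence $H$ commutes with $m$. By the Zariski--van Kampen theorem, they generate the fundamental group of $(\{t_0\}\times\Pi_z\times\Pi_w)\setminus\Sigma$. So the image of $\pi^{(1)}$ in $\pi^{(2)}$ lies in $H$. We get homomorphisms
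$$\pi_1(\Omega_1^*)\to H\times\langle m\rangle\to H\subset\pi^{(2)}.$$
Their composition kills $m$ and defines a homomorphism $\pi_1(\Omega_1)\to\pi^{(2)}$. It preserves the braids of critical values, since the braid of $m$ is trivial. By Lemma \ref{split}, the space $\Omega_1$ has a commuting system of rank $\nu-1$. Therefore so does the fiber $(\{t_0\}\times B_2)\setminus\Sigma$, for all small $t_0\neq0$.

If $g$ is exceptional, apply a dilation $s$ taking $t_0$ to $t$. As $t_0\to0$ we have $s\to0$, so for small $t_0$ it takes $B_2$ into $U$. If $g$ is parabolic, choose $t_0\in\Theta$ and transport the system from $V^\circ_{t_0}$ to $V_t^\circ$ along a path in $\Theta$. Then shrink its loops and the commutation homotopies into $U$ by a dilation. None of these operations changes the winding vectors. \hfill $\Box$

\subsection{Tori of degenerate critical points}
We say that a critical point is {\em of type $g_t$} if it is stably equivalent to $u+ag_t$ for some constants $u$ and $a\neq0$. For exceptional $g$ these are all the non-quasihomogeneous points of the class of $g$.

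Let $W$ be $\PP$ or the base of a miniversal deformation, let $\mu$ be the number of critical points of its members (with multiplicities), and let $g_t$ be admissible. Denote by $W[g_t]$ the set of functions in $W$ such that
\begin{itemize}
\item one critical point is of type $g_t$, and $W$ is a versal deformation of it;
\item the other $\mu-\nu$ critical points are Morse;
\item the $\mu-\nu+1$ critical values are different.
\end{itemize}

\begin{proposition}
\label{cable}
Consider a map $\theta:\T^k\to W[g_t]$. After replacing $\T^k$ by a finite covering, $\theta$ extends to a continuous map
$$\Phi:\T^k\times U\to W,\qquad \Phi(\tau,0)=\theta(\tau),$$
where $U\subset V$ is a small ball, with the following property. The critical values of $\Phi(\tau,v)$ arising from the degenerate point are those of $u(\tau)+a(\tau)(g_t+v)$, for some continuous functions $u$ and $a\neq0$. In the parabolic case $a\equiv1$.

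If the differences of the $\mu-\nu+1$ critical values of $\theta(\tau)$ have full winding rank, then $\rho(W^\circ)\geq k+\nu-1$.
\end{proposition}

\noindent
{\it Proof.} For $\tau\in\T^k$, let $I(\tau)$ be the set of map germs $\kappa:(W,\theta(\tau))\to M$ that induce the deformation $W$ of our degenerate point from $M$, up to stable equivalence. Here $\kappa(\theta(\tau))$ is allowed to be any point $c+g_{t'}$ with $g_{t'}$ admissible. By versality these germs are submersions, and any two of them differ by an equivalence between germs of the deformation $M$.

There are finitely many choices for $t'$, so $I(\tau)$ is finite by \S\ref{facts}(c). The point $\kappa(\theta(\tau))$ can always be chosen in the orbit of $g_t$ under dilations and addition of constants. These operations act on the whole family $M$, hence the cardinality of $I(\tau)$ does not depend on $\tau$. Each $\kappa\in I(\tau)$ defines elements of $I(\tau')$ for all $\tau'$ close to $\tau$, and different germs remain different by analyticity. So the sets $I(\tau)$ form a finite covering of $\T^k$.

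Pass to a component of this covering on which $\kappa(\theta(\tau))$ lies in the above orbit. After one more finite covering we can write
$$\kappa_\tau(\theta(\tau))=u(\tau)+s(\tau)\cdot g_t$$
with a continuous dilation $s(\tau)$, equal to 1 in the parabolic case. Let $L_\tau$ be the affine subspace through $\theta(\tau)$ that is Hermitian orthogonal to the kernel of $d\kappa_\tau$. The restriction of $\kappa_\tau$ to $L_\tau$ is locally invertible, and we put
$$\Phi(\tau,v)=(\kappa_\tau|_{L_\tau})^{-1}\bigl(u(\tau)+s(\tau)\cdot(g_t+v)\bigr).$$
By compactness of the torus, this map is defined for all $v$ in a small ball $U$ and takes $\T^k\times U^\circ$ to $W^\circ$.

Finally, take the images of $k$ generating loops of the torus and of the $\nu-1$ loops from Proposition \ref{gain}. They commute, and we can assume that all of them are pure. Consider the differences $u_i-u_j$ in which at least one value comes from a Morse point of $\theta(\tau)$. They do not vanish on $\T^k\times U$. So they have zero winding numbers along the last $\nu-1$ loops, and full winding rank on the torus. Hence all $k+\nu-1$ winding vectors are independent. \hfill $\Box$

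\section{Proof of Theorem \ref{glob}}

\subsection{The case $n(d-2)\le d$}
The leading forms are of class $A_{d-1}$, $D_4$, $X_9$ or $P_8$. Let $\Lambda$ be the whole parameter space of the standard polynomial miniversal deformation. In the last two cases we take the Legendre normal form, with the modulus running over $\C\setminus\{0,1\}$. By \cite{Lo}, \cite{Ly}, \cite{Jaw}, \cite{Jaw2} (see Theorems 6.1 and 6.2 in \cite{HR}), the space $\Lambda^\circ$ is a finite covering of a configuration space of $\C$, and so is aspherical.

The map $\Aff_n\times\Lambda\to\PP$ is a finite covering. Indeed, the linear substitutions reducing the leading form to a normal form make up a finite covering of the space of non-degenerate forms. After such a substitution, a unique translation puts the polynomial into $\Lambda$. Thus $\Lambda^\circ$ covers the orbifold $\PP^\circ/\Aff_n$, which is therefore aspherical.

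\subsection{Polynomials with an exceptional critical point}
From now on $n(d-2)>d$. So $n=2$ and $d\geq5$, or $n\geq3$ and $d\geq4$, or $n\geq4$ and $d=3$.

If $n=2$, let $g$ be the model of class $Z_{11}$, and give the variables $x,y$ the weights $\frac4{15},\frac15$. If $n\geq3$, let $g$ be the model of class $Q_{10}$, and give the variables $x,y,z,w_1,\dots,w_{n-3}$ the weights $\frac38,\frac13,\frac14,\frac12,\dots,\frac12$. Let $Z$ be the vector space spanned by all monomials of degree $\le d$ and weight $\geq1$.

\begin{proposition}
\label{gen}
A generic polynomial $F\in Z$ belongs to $\PP[g_1]$.
\end{proposition}

\noindent
{\it Proof.} First consider the origin. The space $Z$ contains a non-degenerate quasihomogeneous polynomial $F_1$ of weight 1 stably equivalent to $g$, and a monomial $e'$ spanning the socle of its local algebra. For $d\geq4$ these are $g+\sum w_i^2$ and $e$; for $d=3$ they are $x^2z+y^3+2w_1z^2+\sum w_i^2$ and $w_1yz$. So a generic $F$ has a critical point of the class of $g$ at the origin.

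By the Euler identity, the class of $F_1+e'$ in its own local algebra is a non-zero multiple of $e'$. Hence this germ is not equivalent to a quasihomogeneous one, and the same holds for generic $F$. The local algebra of a generic $F$ is spanned by $e'$ and the monomials of weight less than 1. All of them have degree at most $d$, so the family of all polynomials of degree $\le d$ is versal for this point.

Now consider the leading form and the other critical points. By Sard's theorem, a generic $F$ is Morse on the set of points $p$ for which the map $\varphi\mapsto d\varphi(p)$ from $Z$ to $\C^n$ is surjective. Further, suppose that a generic $F$ takes equal values at two different critical points $p\neq0$ and $q$. Differentiating this equality with respect to $F$, we get
\begin{equation}
\label{sep}
\varphi(p)=\varphi(q)\qquad\mbox{for all }\varphi\in Z.
\end{equation}

Let $d\geq4$. Then $Z$ contains all forms of degree $d$. So the generic leading form is non-degenerate, and the surjectivity holds at all $p\neq0$. Condition (\ref{sep}) gives $q=\zeta p$ with $\zeta^d=1$, $\zeta\neq1$, and then all forms of degree $d-1$ in $Z$ vanish at $p$. But $Z$ contains the $(d-1)$-th powers of all variables, except possibly the one of the smallest weight. So $p$ lies on the axis of this variable, and the restriction of $F$ to this axis is a single non-zero monomial of degree $d$. Such a point $p$ is not critical, a contradiction.

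Let $d=3$. Then $Z$ is spanned by the monomials $w_iw_j$, the cubic monomials divisible by some $w_i$, and $x^3$, $x^2y$, $xy^2$, $y^3$, $x^2z$. The only base point of the linear system of leading forms is given by the $z$-axis, and the cubic $w_1z^2$ is smooth there. By Bertini's theorem the generic leading form is non-degenerate.

The restriction of a generic $F$ to the subspace $\{w=0\}$ is a cuspidal cubic form, which is critical only on the $z$-axis. On this axis $\partial F/\partial w_1$ is a non-zero multiple of $z^2$. So at any critical point $p\neq0$ some coordinate $w_i$ is non-zero. The products of $w_i^2$ with all affine functions lie in $Z$. They give the required surjectivity at $p$, and show that (\ref{sep}) implies $p=q$. \hfill $\Box$
\medskip

Put $D=\dim\PP-n(n+1)-1$. This is the dimension of $\PP$ modulo $\Aff_n$ and additive constants.

\begin{proposition}
\label{rank}
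At a generic point of $Z$, the map given by the non-zero critical values has rank at least $D-\nu+2$.
\end{proposition}

\noindent
{\it Proof.} Let $Q$ be the quotient of the polynomial ring by the Jacobian ideal of a generic $F\in Z$. It is the product of the local algebra $Q_0$ at the origin and one copy of $\C$ for each other critical point $p_j$. The leading forms of the derivatives $\partial_iF$ form a regular sequence. Hence any element of degree $\le d$ of the Jacobian ideal equals $\sum a_i\partial_iF$ with affine functions $a_i$. So the polynomials of degree $\le d$ span a subspace of dimension at least $D+1$ in $Q$.

We claim that this subspace is spanned by $Z$ and the $\nu-1$ basis monomials of $Q_0$ of weight less than 1. Let $F_1$ now denote the part of $F$ of weight 1. Any monomial of weight $\omega<1$ is a combination of basis monomials of weight $\omega$ plus $\sum a_i\partial_iF_1$, where the weight of $a_i$ is less than that of the $i$-th variable. No variable weighs more than twice another, so the functions $a_i$ are affine. Replacing $F_1$ by $F$ in this sum adds only monomials of degree $\le d$ and weight greater than $\omega$. The claim follows by descending induction on $\omega$. Thus the image of $Z$ in $Q$ has dimension at least $D-\nu+2$.

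The differential of our map sends $\varphi\in Z$ to the collection of values $\varphi(p_j)$. It remains to show that it is injective on the image of $Z$ in $Q$. Since $\deg\varphi\le d<n(d-2)$, the Euler--Jacobi formula gives $\operatorname{Res}_F\varphi=0$. If all $\varphi(p_j)$ vanish, then so does the residue at the origin. All monomials of $\varphi$ have weight $\geq1$, so its class in $Q_0$ lies in the socle. Hence this class is zero, and $\varphi=0$ in $Q$. \hfill $\Box$

\subsection{End of the proof}
Put $k=D-\nu+2$. Take a non-empty Zariski open subset of $Z$ contained in $\PP[g_1]$, and a connected finite covering of it on which the critical values are numbered. By Proposition \ref{rank}, some $k$ of the non-zero critical values are algebraically independent. They are differences of critical values, since the value at the origin is zero. Lemma \ref{algtor} and Proposition \ref{cable} now give
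$$\rho(\PP^\circ)\geq k+\nu-1=D+1.$$

Let $Y$ be the homotopy quotient of $\PP^\circ$ by $\Aff_n$. Critical values are invariant under this group, so $\rho(Y)\geq D+1$ as well. On the other hand, the map $\hat Y\to(\C^*)^{\mu(\mu-1)/2}$ with components $u_i-u_j$ takes values in an affine variety of dimension at most $D$. Such a variety has no cohomology in degrees greater than $D$ (see \cite{GM}). So all products of $D+1$ classes $d\log(u_i-u_j)$ vanish on $\hat Y$, and by Lemma \ref{obs} the space $Y$ is not aspherical. \hfill $\Box$

\section{Proof of Theorem \ref{loc}}

By Arnold's classification, a non-simple $\mu=\mbox{const}$ stratum consists of parabolic singularities, or of hyperbolic singularities $T_{p,q,r}$, or of singularities each of which is adjacent to $Q_{10}$, $Z_{11}$ or $E_{12}$.

\subsection{Parabolic singularities}
Up to finitely many equivalence classes, these are the germs $g_t$ with $t\in\Theta$. By Proposition \ref{gain}, we have $\rho(V_t^\circ)\geq\nu-1$. But any product of $\nu-1$ holomorphic 1-forms vanishes on a manifold of dimension $\nu-2$. By Lemma \ref{obs} and (\ref{fib}), the space $X(g_t)$ is not aspherical.

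\subsection{Singularities adjacent to exceptional ones}
For each exceptional $g$ from Table \ref{tab}, the set $B[g_1]$ is analytically constructible. By \S\ref{facts}(a), it is smooth of codimension $\nu-2$, and is dense in the set of functions having a critical point of the class of $g$.

Choose a complex analytic Whitney stratification of $B$ compatible with $\Sigma$, $S$ and these three sets. The strata that are open in $S$ form an open dense subset of $S$. Let $\lambda$ be a point of such a stratum, $c$ its codimension in $B$, and $L$ a small $c$-dimensional complex ball transversal to it at $\lambda$. Then $L\cap S=\{\lambda\}$, and $L$ is transversal to all strata. By the Thom--Mather isotopy theorem (see \cite{GM}), the inclusion $L^\circ\to X(F_\lambda)$ is a homotopy equivalence. In particular, all products of $c+1$ classes $d\log(u_i-u_j)$ vanish on $\hat X(F_\lambda)$. By Lemma \ref{obs}, it is enough to prove that $\rho(X(F_\lambda))\geq c+1$.

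The point $\lambda$ lies in the closure of one of the sets $B[g_1]$. By transversality, the intersection of this closure with $L$ has pure dimension $k=c-\nu+2$, and $B[g_1]\cap L$ is dense in it. Take an irreducible germ, finite over one of its components at $\lambda$, on which all critical values are single-valued holomorphic functions. By \S\ref{facts}(b), their differences vanish simultaneously only over $\lambda$.

Apply Lemma \ref{loctor} to the differences that are not identically zero, taking for $A$ the preimage of the complement of $B[g_1]$. We get a torus $\T^k\to B[g_1]$, arbitrarily close to $\lambda$, on which these differences have full winding rank. Proposition \ref{cable}, applied to a small ball around $\lambda$, gives
$$\rho(X(F_\lambda))\geq k+\nu-1=c+1.$$

\subsection{Hyperbolic singularities}
\label{hyp}
Let $f=x^p+y^q+z^r+axyz$, where $a\neq0$, $p\le q\le r$ and $\frac1p+\frac1q+\frac1r<1$. Then $\mu=p+q+r-1$. Here we use infinitely many commuting systems of rank $\mu-2$ instead of one system of excessive rank.
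\medskip

{\bf A torus of parabolic points.} Choose a triple $(p_0,q_0,r_0)\le(p,q,r)$ among $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. Put $\nu=p_0+q_0+r_0-1$ and $k=\mu-\nu\geq1$. Consider the $k$-parameter deformation
\begin{equation}
\label{abc}
axyz+x^{p_0}R_1(x)+y^{q_0}R_2(y)+z^{r_0}R_3(z)
\end{equation}
of $f$, where the $R_i$ are monic of degrees $p-p_0$, $q-q_0$, $r-r_0$. Put
$$J=R_1(0)^{q_0r_0}R_2(0)^{p_0r_0}R_3(0)^{p_0q_0}.$$
For small $J\neq0$ the origin is a parabolic critical point, whose modulus is a non-constant algebraic function of $J$.

The non-zero critical points of the three polynomials in one variable in (\ref{abc}) give $k$ more critical points on the coordinate axes. Their critical values $u_1,\dots,u_k$ vanish simultaneously only for $f$ itself, so they are algebraically independent. By Lemma \ref{algtor}, there is a torus $\T^{k-1}$ of functions (\ref{abc}) on which $J\neq0$, the values $u_j$ are different and non-zero, and the ratios $u_j/u_k$ have full winding rank.

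The quasihomogeneous dilations of the three polynomials in one variable multiply all $u_j$ by $s^{pqr}$, and multiply $J$ by a positive power of $s$. Passing to a finite covering of the torus and applying a dilation that depends on the point, we can make $J$ equal to any prescribed non-zero constant without changing the ratios. Take this constant small and generic. Then our functions are close to $f$, and have at the origin a point of one fixed admissible parabolic type $g_t$. The $k$ other critical points are Morse, since $\nu+k=\mu$. Proposition \ref{cable} provides a map
$$\Phi:\T^{k-1}\times U^\circ\to X(f).$$
Here $U^\circ\simeq V_t^\circ$, and the $\nu$ small critical values of $\Phi(\tau,v)$ are exactly those of $g_t+v$.
\medskip

{\bf Conjugate systems.} Let $\alpha_1,\dots,\alpha_{\nu-1}$ be a commuting system in $U^\circ$. Let $\mathcal G$ be the group of classes of pure loops in the total space $(\Theta\times V)^\circ$ of the bundle from \S\ref{change}. The fundamental group of the fiber is a normal subgroup in that of the total space. So for any $\gamma\in\mathcal G$ the elements $\gamma\alpha_i\gamma^{-1}$ again form a commuting system in $U^\circ$. Together with $\pi_1(\T^{k-1})$, they define a homomorphism
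$$\psi_\gamma:\Z^{\mu-2}\to\pi_1(\hat X(f)).$$

Let $K$ be the space of ordered $\mu$-tuples of different points of $\C$ modulo $\Aff_1$. It is an aspherical affine variety of dimension $\mu-2$, and $\pi_1(K)$ is the pure braid group modulo the full twist. Denote by $\Gamma\subset\pi_1(K)$ the image of $\pi_1(\hat X(f))$.

Let $b(\gamma)\in\pi_1(K)$ be obtained by placing the braid of $\gamma$ in a small disc containing the $\nu$ small critical values, and keeping the other values fixed. It commutes with the braids coming from $\T^{k-1}$. Hence, as homomorphisms to $\pi_1(K)$,
\begin{equation}
\label{conj}
\psi_\gamma=b(\gamma)\,\psi_1\,b(\gamma)^{-1}.
\end{equation}

\begin{lemma}
\label{cos}
There are infinitely many different cosets $\Gamma b(\gamma)$.
\end{lemma}

\noindent
{\it Proof.} Choose a distinguished basis $\delta_1,\dots,\delta_\mu$ of vanishing cycles of $f$, whose first $\nu$ elements form a distinguished basis of the Milnor lattice $H_0$ of $g_t$ (regarded as a function of three variables). Braids act on distinguished bases considered up to signs. The braid of a loop in $X(f)$ fixes our basis, because the Milnor lattice is trivialized over the whole ball $B$. The full twist acts on this basis as the classical monodromy $h$ of $f$, or as its inverse. The braid of $\gamma$ replaces $\delta_1,\dots,\delta_\nu$ by their images under the monodromy operator $m_\gamma$ of the lattice $H_0$ along $\gamma$.

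Therefore, if $b(\gamma)\in\Gamma$, then $m_\gamma\delta_i=\pm h^l\delta_i$ for some $l$ and all $i\le\nu$. The signs are all equal, since the Dynkin diagram of $g_t$ is connected. So the operators $m_\gamma$ with $b(\gamma)\in\Gamma$ commute with each other.

On the other hand, the radical of the intersection form on $H_0$ is identified by the tube map with the first homology group of the elliptic curve at infinity of the Milnor fiber. These curves form a family over $\Theta$ with non-constant $j$-invariant. So $\mathcal G$ acts on the radical through a subgroup of finite index in $\operatorname{SL}(2,\Z)$, which has no abelian subgroups of finite index. Hence $b^{-1}(\Gamma)$ has infinite index in $\mathcal G$. \hfill $\Box$
\medskip

\noindent
{\it End of the proof of Theorem \ref{loc}.} Let $\phi:\T^{\mu-2}\to K$ be a map inducing $\psi_1$. Divide all differences of critical values by the difference between $u_k$ and one of the small values. The resulting functions are defined on $K$. They have full winding rank on this torus, by the same argument as at the end of the proof of Proposition \ref{cable}. So the class of $\phi$ in $H_{\mu-2}(K,\Q)$ is non-zero.

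Let $\tilde K\to K$ be the covering corresponding to $\Gamma$. The Lyashko--Looijenga map of the component of $\hat X(f)$ containing the base point lifts to $\tilde K$. Suppose that $X(f)$ is aspherical. Then each $\psi_\gamma$ is induced by a map $\T^{\mu-2}\to\hat X(f)$. By (\ref{conj}), its projection to $K$ is homotopic to $\phi$, with the base point running along $b(\gamma)$. Lifting this homotopy, we get a lift $\phi_\gamma$ of $\phi$ to $\tilde K$, whose base point is the coset $\Gamma b(\gamma)$. The classes of all these lifts lie in the image of the finite-dimensional space $H_{\mu-2}(\hat X(f),\Q)$.

Replace $K$ by a homotopy equivalent finite complex of dimension $\mu-2$, and make $\phi$ cellular. Then $H_{\mu-2}(\tilde K,\Q)$ is the space of top-dimensional cellular cycles of $\tilde K$, and every $\phi_\gamma$ gives a non-zero cycle. Any cell of $\tilde K$ is met by only finitely many lifts of $\phi$. By Lemma \ref{cos} there are infinitely many different lifts $\phi_\gamma$, so infinitely many of these cycles have pairwise disjoint sets of top-dimensional cells. They are linearly independent, a contradiction. \hfill $\Box$

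\end{document}
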